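\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title{Radiation from Nonlinear Water Waves\\ Guided by a Submerged Ridge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
In the linear theory of gravity water waves, every submerged ridge guides waves which are periodic along the crest and decay away from it. We ask whether these waves persist for the full free-boundary Euler equations, and we answer in the negative for the fundamental mode.

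For every ridge profile, and almost every height and wavelength, no small steady guided wave has a speed close to the linear one. The obstruction is radiation at a harmonic whose order can be arbitrarily large. For every ridge and all wavelengths outside a discrete set, no solution stays close to a trapped standing wave of amplitude $\eps$ for a time $\eps^{-2}$. In both cases we prove the required Fermi Golden Rule rather than assume it.

\section{Introduction}
In this paper we consider irrotational gravity waves over a straight submerged ridge. Gravity and the depth far from the ridge are equal to one, and there is no surface tension. The fluid occupies the region $-1+hb(x)<z<\eta(t,x,y)$, where $h\in(0,1)$ is the height of the ridge and $b$ is its profile. The velocity potential $\Phi$ is harmonic, has zero normal derivative on the bottom, and satisfies
\begin{equation}\label{WW}
\eta_t+\eta_x\Phi_x+\eta_y\Phi_y=\Phi_z,\qquad
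\Phi_t+\tfrac12|\nabla\Phi|^2+\eta=0\qquad\text{on } z=\eta .
\end{equation}

For every $k>0$ the linearization of \eqref{WW} at rest has a solution $\varphi(x,z)e^{i(ky-\omega t)}$ with $\varphi$ positive and exponentially decaying in $x$. We call it the \emph{fundamental trapped mode}. Trapped modes go back to the edge wave of Stokes on a beach. They were found by Ursell \cite{U} above a submerged cylinder and by Jones \cite{J} above ridges. They underlie Lavrent'ev's suggestion that ridges guide tsunamis, which Garipov \cite{Ga} studied in the linear setting. See \cite{BJ,KMV} for the linear theory.

Over a flat bottom, linear periodic waves continue to exact solutions, the Stokes waves. Our main result is that the fundamental trapped mode has no such continuation, apart from a null set of parameters $(h,k)$. We also show that the standing wave formed by two such modes cannot be followed for a time of order (amplitude)$^{-2}$.

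The reason is that the nonlinearity produces the harmonics $e^{in(ky-\omega t)}$, and from some order $N$ on these propagate away from the ridge. For long waves $N$ is the first integer above $(1+\frac34S^2)^{1/2}$, where $S$ is the area of the cross-section of the ridge. So $N$ is unbounded, and no calculation to a fixed order can decide the question. We show that infinitely many harmonics have a nonzero outgoing amplitude. We continue these amplitudes analytically to the long wave limit, where they solve a boundary value problem for the Boussinesq equation. If only finitely many were nonzero, the limit would be a multisoliton, and no multisoliton satisfies the boundary condition.

The closest earlier results known to us concern edge waves. Whitham \cite{W} computed the first nonlinear corrections to the progressive edge wave. Guza and Bowen \cite{GB} and Minzoni and Whitham \cite{MW} found by formal expansions that a standing edge wave emits a second harmonic. Exact edge waves exist if vorticity is allowed \cite{Co}. The existence theorems for standing and doubly periodic gravity waves \cite{IPT,IP} concern waves which do not decay. We know of no earlier rigorous result on the persistence of trapped modes for \eqref{WW}.

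The nonlinear Fermi Golden Rule is due to Sigal \cite{S} and to Soffer and Weinstein \cite{SW}. Its version of arbitrary order, obtained by expanding in the amplitude of the mode, appears in \cite{GS,BC}. These papers treat semilinear equations. They either assume that the coupling to radiation is nonzero, or obtain this for generic nonlinearities. Here the nonlinearity is fixed.

Our results leave the following questions open:

(1) the exceptional parameters, the higher trapped modes, and waves of large amplitude;

(2) the existence of the solutions up to time $\eps^{-2}$, and their decay law afterwards.

We write $\langle x\rangle=(1+x^2)^{1/2}$ and $\partial_\nu$ for the outer normal derivative. The space $H^r_\gamma$ consists of the functions $f$ with $e^{\gamma\langle x\rangle}f\in H^r$, and $H^\infty_\gamma=\bigcap_rH^r_\gamma$. We fix smooth functions $\chi_\pm(x)$ with $\chi_++\chi_-=1$ and $\chi_\pm=1$ for $\pm x\ge1$.

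\section{Hamiltonian Structure and Guided Waves}\label{sec:eq}
Throughout the paper we assume
\begin{enumerate}
\item[(bA)] $b\in C_c^\infty(\R)$, $b\ge0$ and $\max b=1$.
\end{enumerate}
Let $\Omega=\{(x,z):-1+hb(x)<z<0\}$ and $S=h\int b\,dx$. All functions have period $2\pi/k$ in $y$.

Let $\psi=\Phi|_{z=\eta}$, and let $G(\eta)$ be the Dirichlet--Neumann operator. With $\nabla=(\partial_x,\partial_y)$, the system \eqref{WW} has the Hamiltonian form
\begin{equation}\label{ZCS}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\tfrac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\end{equation}
For small $\eta\in H^6$ we have $\|G(\eta)\psi\|_{H^2}\le C\|\nabla\psi\|_{H^6}$, the operator $G(\eta)$ is analytic in $\eta$, and
\begin{equation}\label{DN}
G(\eta)\psi=G_0\psi-G_0(\eta G_0\psi)-\nabla\cdot(\eta\nabla\psi)
+O_{H^2}(\|\eta\|_{H^6}^2\|\nabla\psi\|_{H^6}).
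\end{equation}
See \cite[Chapter 3 and Appendix A]{L}; the proof is the same when one variable is periodic. The operator $G_0=G(0)$ is self-adjoint, and $0\le G_0\le-\Delta$.

A \emph{guided wave} of frequency $\omega'$ is a solution $u=(\eta,\Phi)$ of \eqref{WW} which depends on $(t,y)$ only through $\theta=ky-\omega't$, and for which $\eta$ and $\nabla\Phi$ decay in $x$. It is \emph{trivial} if $\eta=0$ and $\Phi$ is constant.

To measure guided waves, fix a smooth function $\varpi(z)$ which equals $1$ near $0$ and vanishes for $z\le-(1-h)/2$. Put
\begin{equation}\label{flat}
\tilde\Phi(x,\theta,z)=\Phi(x,\theta,z+\varpi(z)\eta),\qquad (x,z)\in\Omega,
\end{equation}
and
$$
\|u\|_r=\|\langle x\rangle^r\eta\|_{H^r}+\|\langle x\rangle^r\nabla_{x,\theta,z}\tilde\Phi\|_{H^r}.
$$

\section{Existence of the Trapped Mode}
We recall the facts we need from \cite{J,BJ}. Let
$$
\lambda(h,k)=\inf_{\phi\in H^1(\Omega)}
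\frac{\int_\Omega(|\nabla\phi|^2+k^2\phi^2)}{\int_\R\phi(x,0)^2dx}.
$$
This is the bottom of the spectrum of $G_0$ on functions $f(x)e^{iky}$. The essential spectrum there is $[k\tanh k,\infty)$. The trial function $e^{-\delta|x|}\cosh k(z+1)$ with $\delta$ small, and comparison with a flat layer of depth $1-h$, give
\begin{equation}\label{lam}
k\tanh(k(1-h))\le\lambda<k\tanh k .
\end{equation}
So $\lambda$ is an isolated eigenvalue. It is simple, and the minimizer $\varphi$ is positive. We set $\omega=\sqrt\lambda$.

To vary $h$ near $h_0$, we map the fluid domain to the one for $h_0$ by a diffeomorphism which is analytic in $h$ and is the identity near $z=0$ and for large $|x|$. Analytic perturbation theory shows that $\lambda$ is real analytic on
$$P=\{(h,k):0<h<1,\ k>0\}.$$
Hadamard's formula gives
\begin{equation}\label{mono}
\partial_h\lambda\int\varphi(x,0)^2dx=-\int b\,(|\nabla\varphi|^2+k^2\varphi^2)\big|_{z=-1+hb}\,dx<0 .
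\end{equation}

\section{Linearized Equation and Resonances}\label{sec:lin}
\subsection{The outgoing problem}
For $p,\mu\ge0$ define
$$
\cL(p,\mu)\phi=\big((-\Delta+p^2)\phi\ \text{in }\Omega,\ \
(\partial_z-\mu)\phi\ \text{on }z=0,\ \ \partial_\nu\phi\ \text{on the bottom}\big).
$$
Let $\kappa(\mu)\ge0$ solve $\kappa\tanh\kappa=\mu$. On $(-1,0)$, with these boundary conditions, $-\partial_z^2$ has the eigenvalue $-\kappa(\mu)^2$, and all its other eigenvalues exceed $\pi^2/4$. We write
$$
E_{p,\alpha}(x,z)=e^{-\alpha x}\cosh\big(\sqrt{p^2-\alpha^2}\,(z+1)\big).
$$
This solves the homogeneous problem over a flat bottom if $\alpha^2=p^2-\kappa(\mu)^2$. Choose the root $\alpha$ in $[0,\infty)\cup-i[0,\infty)$, and a weight $\gamma$ with $\re\alpha<\gamma<(p^2+\pi^2/4)^{1/2}$. Define
$$
\cA(p,\mu)(c_+,c_-,w)=\cL(p,\mu)\Big(\sum_\pm c_\pm\chi_\pm E_{p,\alpha}(\pm x,z)+w\Big)
$$
as an operator from $\C^2\times H^2_\gamma(\Omega)$ to $H^0_\gamma(\Omega)\times H^{1/2}_\gamma(\partial\Omega)$.

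We use the following standard fact about self-adjoint elliptic problems in domains with cylindrical ends \cite[Chapter 5]{NP}. Such a problem is Fredholm on $H^2_\gamma$ if no exponent of a separated solution has real part $\pm\gamma$. Its index is minus one half of the number of exponents with real part in $(-\gamma,\gamma)$, counted with multiplicity over all ends. Here this index is $-2$. Hence $\cA(p,\mu)$ is Fredholm of index zero.

Separation of variables for large $|x|$ shows that the kernel of $\cA(p,\mu)$ does not depend on $\gamma$. It also shows that the kernel contains every solution of $\cL(p,\mu)\phi=0$ which has the displayed form with merely $w\in L^2$.

For the $n$-th harmonic put
$$
\cA_n=\cA(nk,n^2\lambda),\qquad \alpha_n^2=n^2k^2-\kappa(n^2\lambda)^2 .
$$
We have $\alpha_1>0$. Since $\kappa(\mu)^2/\mu$ increases to infinity, $\alpha_n^2/n^2$ decreases strictly to $-\infty$. In particular, at most one $\alpha_n$ vanishes. Let $N\ge2$ be the first index with $\alpha_N^2<0$. The harmonics $n\ge N$ radiate.

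\begin{lemma}\label{nonres}
Let $n=n_1+\dots+n_j$ with $j\ge2$ and $n_i\ge1$, and let $\alpha=\sum\alpha_{n_i}$. Then $\re\alpha_n\le\re\alpha<nk$ and $\alpha^2\ne\alpha_n^2$.
\end{lemma}
\begin{proof}
Clearly $\re\alpha_{n_i}<n_ik$. If $\alpha_n\ge0$, then $\alpha_{n_i}>n_i\alpha_n/n$, so $\alpha>\alpha_n$. Now let $\alpha_n^2<0$. Either $\re\alpha>0$, or $\re\alpha_{n_i}=0$ for all $i$. In the second case $|\alpha_{n_i}|<n_i|\alpha_n|/n$, so $|\alpha|<|\alpha_n|$.
\end{proof}

\subsection{The outgoing amplitudes}
We solve \eqref{WW}, with $\theta=ky-\omega t$, in formal power series
$$
\Phi=\sum_{n\ge1}\Phi_n(x,z)Z^n,\qquad \eta=\sum_{n\ge1}\eta_n(x)Z^n,\qquad Z=e^{i\theta}.
$$
Values at $z=\eta$ are defined by Taylor expansion at $z=0$. Put
$$
K=\nabla_{x,y}\cdot\int_0^\eta\nabla_{x,y}\Phi\,dz,\qquad
B=\tfrac12|\nabla_{x,y,z}\Phi|^2\big|_{z=\eta}-\omega\int_0^\eta\Phi_{\theta z}\,dz .
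$$
The coefficients $K_n$, $B_n$ of $Z^n$ involve only lower harmonics, and the equations read
\begin{equation}\label{hier}
\cL(nk,n^2\lambda)\Phi_n=(0,\ K_n+in\omega B_n,\ 0),\qquad
\eta_n=in\omega\Phi_n|_{z=0}-B_n .
\end{equation}

Consider first a flat bottom. For a finitely supported multi-index $\bm=(m_1,m_2,\dots)$ let $n_\bm=\sum jm_j$ and $\alpha_\bm=\sum m_j\alpha_j$. There are unique constants $c_\bm$, equal to $1$ when $|\bm|=1$, such that
\begin{equation}\label{far}
\Phi^a=\sum_{\bm\ne0}c_\bm\,a^\bm E_{n_\bm k,\alpha_\bm}Z^{n_\bm}
\end{equation}
solves \eqref{hier} for all sequences $a=(a_1,a_2,\dots)$. Indeed, in the equation for $c_\bm$ this unknown is multiplied by
\begin{equation}\label{den}
\kappa\sinh\kappa-n_\bm^2\lambda\cosh\kappa,\qquad \kappa^2=n_\bm^2k^2-\alpha_\bm^2 .
\end{equation}
This factor can vanish only if $\alpha_\bm^2=\alpha_{n_\bm}^2$, or if $\alpha_\bm^2$ is real and larger than $n_\bm^2k^2$. Lemma \ref{nonres} excludes both cases when $|\bm|\ge2$.

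Over the ridge we look for a solution of the form
\begin{equation}\label{out}
\Phi_n=\sum_\pm\chi_\pm\Phi^{a^\pm}_n(\pm x,z)+w_n,\qquad
w_n\in H^\infty_{\gamma_n},\quad\gamma_n=\re\alpha_n+\delta/n,
\end{equation}
where $\delta>0$ is small, depending on the number of harmonics considered. We take $\Phi_1=\varphi$. Since $\varphi>0$, we have $a_1^+>0$, and we normalize $\varphi$ by $a_1^+=1$.

Call $(h,k)$ \emph{$n$-regular} if $\cA_2,\dots,\cA_n$ are invertible. At such a point \eqref{hier} and \eqref{out} determine $(a_m^\pm,w_m)$ for $m\le n$. To see this, substitute \eqref{out} in the $m$-th equation. The terms without a factor $w_j$ cancel for large $|x|$. The terms with a factor $w_j$, $j<m$, lie in $H^\infty_{\gamma_m}$ by Lemma \ref{nonres}. So we obtain an equation for $\cA_m(a_m^+,a_m^-,w_m)$ with a right-hand side in the correct space.

We can now state the conditions used in this paper.
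\begin{enumerate}
\item[(SA)] $\alpha_n\ne0$ for all $n$.
\item[(SB)] $\cA_n$ is invertible for all $n\ge2$.
\item[(FGR)] $a_n^+\ne0$ for some $n\ge N$.
\end{enumerate}

\section{Main Results}
\begin{theorem}\label{T1}
Let $(h,k)$ satisfy (SA), (SB) and (FGR). There are $r\in\mathbb N$ and $\delta>0$ such that every guided wave $u$ of frequency $\omega'$ with
$$\|u\|_r+|\omega'-\omega|<\delta$$
is trivial.
\end{theorem}

\begin{theorem}\label{T2}
Let $b$ satisfy (bA).
\begin{enumerate}
\item[(A)] Conditions (SA), (SB) and (FGR) hold for almost every $(h,k)\in P$.
\item[(B)] Let $h$ be any height for which $\sigma=(1+\frac34S^2)^{1/2}$ is not an integer. There is $k_*>0$ such that the three conditions hold for all but countably many $k\in(0,k_*)$. On this interval $N=\lfloor\sigma\rfloor+1$.
\end{enumerate}
In both cases $a_n^+\ne0$ for infinitely many $n$.
\end{theorem}

For standing waves, let $e$ be the $L^2$-normalized positive multiple of $\varphi(x,0)\cos ky$, and put
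$$
W_\zeta=(\re\zeta\;e,\ \omega^{-1}\im\zeta\;e),\qquad
\|(\eta,\psi)\|=\|\eta\|_{H^6}+\|\nabla\psi\|_{H^6}.
$$
The linearization of \eqref{ZCS} has the solutions $W_{\zeta(t)}$ with $\zeta(t)=\eps e^{-i\omega t}$.

\begin{theorem}\label{T3}
Let $b$ satisfy (bA) and let $h\in(0,1)$. For every $k$ outside a discrete subset of $(0,\infty)$ there are $\delta,\eps_0>0$ with the following property. If $0<\eps<\eps_0$, and a solution $(\eta,\psi)\in C^1([0,T_0];H^7\times H^7)$ of \eqref{ZCS} satisfies
\begin{equation}\label{close}
\inf_{|\zeta|=\eps}\|(\eta,\psi)(t)-W_\zeta\|\le\delta\eps\qquad(0\le t\le T_0),
\end{equation}
then $T_0<\eps^{-2}$.
\end{theorem}

\begin{remark}
No symmetry of the ridge or of the solutions is assumed. Theorem \ref{T3} needs no spatial weights. It excludes periodic, quasi-periodic and all other global solutions which stay near the standing mode in the sense of \eqref{close}.
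\end{remark}

Theorem \ref{T1} is proved in Section \ref{sec:T1}, Theorem \ref{T2} in Sections \ref{sec:long} and \ref{sec:T2}, and Theorem \ref{T3} in Section \ref{sec:T3}.

\section{Expansion of Small Guided Waves}\label{sec:T1}
In this section we prove Theorem \ref{T1}. For functions on $\Omega$ or $\partial\Omega$ let $|v|_r=\|\langle x\rangle^rv\|_{H^r}$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{apriori}
Assume (SA) and (SB). For every $r$ there are $r'$, $C$ and a neighborhood of $\omega$ with the following property. Let $\omega'$ lie in this neighborhood, let $m\ge0$ be an integer, and let $|\nabla v|_{r'}+m|v|_{r'}<\infty$. If $m=1$, assume also that $\int(v\varphi)(x,0)dx=0$. Then
$$
|\nabla v|_r+m|v|_r\le C(1+m)^{r'}\,|\cL(mk,m^2\omega'^2)v|_{r'} .
$$
\end{lemma}

Suppose that Theorem \ref{T1} fails. Then there are nontrivial guided waves $u=u_j$, of frequencies $\omega'=\omega_j$, with $\|u_j\|_j+|\omega_j-\omega|\le1/j$. Let $\eps=\|u_j\|_0>0$.

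We write $v=\cO(\eps^p)$ if, for all $r$ and all $\delta>0$, the $r$-th norm of $v$ is $O(\eps^{p-\delta})$ as $j\to\infty$. By interpolation, $u=\cO(\eps)$. These orders add under multiplication. They are not affected by the loss of derivatives and weights in Lemma \ref{apriori}.

Write \eqref{WW} in the variables \eqref{flat}, and multiply Laplace's equation by $(1+\varpi'\eta)^3$. The Fourier coefficients $u_m=(\eta_m,\tilde\Phi_m)$ in $\theta$ then satisfy
\begin{equation}\label{modes}
\cL(mk,m^2\omega'^2)\tilde\Phi_m=\mathcal N(u)_m,\qquad
\eta_m=im\omega'\tilde\Phi_m|_{z=0}+\mathcal B(u)_m .
\end{equation}
Here $\mathcal N$ and $\mathcal B$ are differential polynomials in $\eta$ and $\nabla\tilde\Phi$ without constant or linear terms. Lemma \ref{apriori} shows that the sum of the harmonics with $|m|\ne1$ is $\cO(\eps^2)$.

Decompose $\tilde\Phi_1=\zeta\varphi+v$ with $\int(v\varphi)(x,0)dx=0$. Green's formula with $\varphi$ gives $\zeta(\lambda-\omega'^2)=\cO(\eps^2)$. Lemma \ref{apriori} then gives $v=\cO(\eps^2)$. By the definition of $\eps$, the numbers $|\zeta|$ and $\eps$ are comparable, and so
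\begin{equation}\label{freq}
\omega'-\omega=\cO(\eps).
\end{equation}

\begin{lemma}\label{orders}
For each $p\ge1$, the sum $u_{\ge p}$ of the harmonics with $|m|\ge p$ is $\cO(\eps^p)$. Moreover, there is a smooth, rapidly decreasing pair $U_p$, independent of $j$, such that
$$u_p=\zeta^pU_p+\cO(\eps^{p+1}).$$
\end{lemma}
\begin{proof}
The case $p=1$ has just been proved. Assume the lemma for all indices below $p$.

In each monomial of $\mathcal N$ and $\mathcal B$, split every factor into $u_{\ge p-1}$ and single harmonics with $|m|\le p-2$. A product containing $u_{\ge p-1}$ is $\cO(\eps^p)$, since it has at least two factors. A product of single harmonics $m_i$ contributes to $|m|\ge p$ only if $\sum|m_i|\ge p$, and it is then $\cO(\eps^p)$ as well. Lemma \ref{apriori} gives the first claim.

Now split every factor into $u_{\ge p}$ and single harmonics. All contributions to the harmonic $p$ are $\cO(\eps^{p+1})$, except the products of positive harmonics $m_i<p$ with $\sum m_i=p$. By the induction hypothesis and \eqref{freq},
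$$
\cL(pk,p^2\lambda)(\zeta^{-p}\tilde\Phi_p)=f_p+\cO(\eps),
$$
where $f_p$ is the coefficient of $Z^p$ in $\mathcal N(\sum_{m<p}U_mZ^m)$ at $\omega'=\omega$. Apply Lemma \ref{apriori} to the difference of two members of the sequence. We find that $\zeta^{-p}\tilde\Phi_p$ converges in every norm $|\cdot|_r$, with error $\cO(\eps)$. The second equation in \eqref{modes} gives the same for $\eta_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The series $\sum U_pZ^p$ solves the transformed equations formally, with frequency $\omega$. The substitution \eqref{flat} is invertible on formal series in $Z$, and it preserves rapid decrease of the coefficients. We obtain a rapidly decreasing solution $(\eta_n^*,\Phi_n^*)$ of \eqref{hier} with $\Phi_1^*=\varphi$.

We show by induction that $\Phi_n^*=\Phi_n$, and that $a_n^\pm=0$ if $n\ge N$. Assume this below $n$. Then every term of \eqref{out} decays exponentially, except possibly those with the coefficients $a_n^\pm$. The difference $\Phi_n-\Phi_n^*$ solves the homogeneous equation, so it belongs to the kernel of $\cA_n$. It vanishes by (SB). If $n\ge N$, the decay of $\Phi_n^*$ forces $a_n^\pm=0$. This completes the induction and contradicts (FGR).
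\end{proof}

\section{The Long Wave Limit}\label{sec:long}
In this section $h$ is fixed and $k\to0$. We set $\beta=\sqrt3\,S/2$, so that $\sigma^2=1+\beta^2$.

\subsection{Matching across the ridge}
\begin{lemma}\label{match}
Let $p^2,\mu=O(k^2)$, and let $\ell=k$ or $\ell=k^2$. Let $V^\pm$ be sums of a bounded number of terms $cE_{p,\alpha}$ with $\alpha=O(\ell)$ and $|c|\le M$. Suppose that $g^\pm=(\partial_z-\mu)V^\pm|_{z=0}$ is $O(Mk^3)$ on bounded sets. Let $\phi=\chi_+V^++\chi_-V^-+w$, with $w\in H^\infty_1$, satisfy
$$
\cL(p,\mu)\phi=(0,\ \chi_+g^++\chi_-g^-+R,\ 0),\qquad R=O(Mk^3)\ \text{in }H^\infty_1 .
$$
Then $w=O(M\ell)$ in $H^\infty_1$, and at the point $(x,z)=(0,-1)$
\begin{equation}\label{jump}
V^+-V^-=O(M\ell),\qquad V_x^+-V_x^-=-Sp^2V^++O(Mk^3).
\end{equation}
\end{lemma}
\begin{proof}
Let $J=(V^+-V^-)(0,-1)$. All derivatives of $V^\pm$ are $O(M\ell)$ on bounded sets. Hence
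$$
\cL(0,0)(J\chi_++w)=O(M\ell+k^2\|w\|_{H^2_1})\quad\text{in }H^0_1\times H^{1/2}_1 .
$$
The map $(J,w)\mapsto\cL(0,0)(J\chi_++w)$ has closed range. It is injective, because a harmonic function with zero Neumann data and finite Dirichlet integral is constant. This gives the bound on $J$, and with elliptic regularity the bound on $w$.

Let $V=V^\pm$ for $\pm x>0$. Integrate $\Delta\phi=p^2\phi$ over $\Omega\cap\{|x|<L\}$. Subtract the integrals of $\Delta V^\pm=p^2V^\pm$ over $\{0<\pm x<L,\ -1<z<0\}$, and let $L\to\infty$. This gives
$$
p^2\int_\Omega(\phi-V)-p^2\int_{\rm ridge}V
=\int_\R(\phi-V)_z(x,0)\,dx+\int_{-1}^0(V_x^+-V_x^-)(0,z)\,dz .
$$
We have $\phi-V=O(M\ell e^{-|x|})$. By the boundary condition, the first term on each side is $O(Mk^3)$. Replacing the other two integrands by their values at $(0,-1)$ costs $O(Mk^2\ell)$. This proves \eqref{jump}.
\end{proof}

Apply the lemma to $\varphi$, for which $0<\alpha_1<k$. With $\ell=k$ we get $a_1^-=1+O(k)$ and $\alpha_1=\frac12Sk^2+O(k^3)$. We may then take $\ell=k^2$, and we obtain
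\begin{equation}\label{first}
\alpha_1=\tfrac12Sk^2+O(k^3),\quad a_1^-=1+O(k^2),\quad w_1=O(k^2),\quad\lambda=k^2+O(k^4).
\end{equation}
Since $\kappa(\mu)^2=\mu+\mu^2/3+O(\mu^3)$, we have $\alpha_n^2=n^2\alpha_1^2-\frac13(n^4-n^2)k^4+O(k^6)$. Therefore
\begin{equation}\label{rho}
\sqrt3\,k^{-2}\alpha_n\to\rho_n,\qquad \rho_n^2=n^2(\sigma^2-n^2),\qquad\rho_1=\beta .
\end{equation}

\subsection{The limit of the amplitudes}
From now on assume $\sigma\notin\mathbb Z$. Then $\rho_n\in(0,\infty)\cup-i(0,\infty)$. Let
$$Q(n,\rho)=\rho^2-\sigma^2n^2+n^4,\qquad \rho_\bm=\sum m_j\rho_j .$$
The proof of Lemma \ref{nonres} shows that $Q(n_\bm,\rho_\bm)\ne0$ for $|\bm|\ge2$.

Put $s=i\theta$, so that $Z=e^s$, and consider
\begin{align}
&f_{XX}-\sigma^2f_{ss}+f_{ssss}+6f_{ss}^2=0,\label{Bq}\\
&f_X+\beta f_{ss}=0\quad\text{at }X=0.\label{Bbc}
\end{align}
As in \eqref{far}, there are unique constants $d_\bm$, equal to $1$ when $|\bm|=1$, such that
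\begin{equation}\label{fser}
f=\sum_{\bm\ne0}d_\bm A^\bm e^{-\rho_\bm X}Z^{n_\bm}
\end{equation}
solves \eqref{Bq} for all $A=(A_1,A_2,\dots)$. In the coefficient of $Z^n$ in \eqref{Bbc}, the number $A_n$ is multiplied by $n^2\beta-\rho_n$. This is zero for $n=1$ and nonzero for $n\ge2$. So \eqref{Bbc} determines all $A_n$ from $A_1$. We take $A_1=3/(4i)$.

\begin{proposition}\label{limit}
For each $n\ge2$, the point $(h,k)$ is $n$-regular when $k$ is small, and
$$k^{n-1}a_n^\pm\to\tfrac{4i}3\,nA_n .$$
\end{proposition}
\begin{proof}
Apply Lemma \ref{match}, with $\ell=k^2$, to an element $(c_+,c_-,w)$ of the kernel of $\cA_n$, and let $M=\max|c_\pm|$. We get $c_+-c_-=o(M)$ and $(n^2\beta-\rho_n)c_+=o(M)$. So $M=0$, and then $w=0$. Thus $\cA_n$ is invertible for small $k$.

Replace $Z$ by $kZ$ and write $\Phi=k\Psi$. The amplitudes of $\Psi$ are $k^{n-1}a_n^\pm$. We prove by induction on $n$ that, with $X=k^2|x|/\sqrt3$, the coefficients of the exponential terms of $\Psi_n$ on each side converge to those of $\frac{4i}3f_s$. We also prove that the remainder of $\Psi_n$ in \eqref{out} is $O(k^2)$ in $H^\infty_1$. For $n=1$ this is \eqref{first}.

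Consider first the series \eqref{far}. In the lower harmonics,
$$
\Phi_y=k^2\Psi_\theta,\qquad \eta=k^2\Psi_\theta+O(k^4),\qquad
\Phi_x=O(k^3),\qquad\partial_z^j\Phi=O(k^3)\quad(j\ge1).
$$
Each derivative in $y$ gives a factor $O(k)$, and each derivative in $x$ a factor $O(k^2)$. Hence, coefficient by coefficient,
$$
K+\omega B_\theta=\tfrac32k^5(\Psi_\theta^2)_\theta+o(k^5).
$$
By \eqref{rho}, the factor \eqref{den} equals $-\frac13k^4(Q(n_\bm,\rho_\bm)+o(1))$. So the terms of $\Psi_n$ with $|\bm|\ge2$ converge, and their limits obey
$$
\Psi_{XX}-\sigma^2\Psi_{ss}+\Psi_{ssss}=\tfrac{9i}2(\Psi_s^2)_s .
$$
For $\Psi=\frac{4i}3f_s$ this is the $s$-derivative of \eqref{Bq}.

Next apply Lemma \ref{match} to $\Psi_n$, with $\ell=k^2$ and $M=C(1+k^{n-1}\max|a_n^\pm|)$. The functions $g^\pm$ are $O(k^4)$ by the preceding calculation. The function $kR$ is the difference between $K_n+in\omega B_n$ and its two far fields. Each of its terms contains at least two factors of size $O(k^2)$, and either has compact support or has a factor in $H^\infty_1$. Thus $R=O(k^3)$.

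By \eqref{jump}, the two far fields $V^\pm$ of $\Psi_n$ satisfy
$$
V^+-V^-=O(Mk^2),\qquad\tfrac12(V^+_X+V^-_X)+\beta n^2V^+=O(Mk)\qquad\text{at }X=0 .
$$
This is a linear system for the two numbers $k^{n-1}a_n^\pm$. Its limit is invertible, because $n^2\beta\ne\rho_n$. So $M$ is bounded, and both numbers converge to the value prescribed by \eqref{Bbc}. The bound on the remainder is part of Lemma \ref{match}.
\end{proof}

\subsection{Infinitely many harmonics radiate}
\begin{proposition}\label{infinite}
If $\sigma\notin\mathbb Z$, then $A_n\ne0$ for infinitely many $n$.
\end{proposition}
\begin{proof}
For $\tau=e^f$, equation \eqref{Bq} is the bilinear Boussinesq equation
\begin{equation}\label{bil}
\tau\tau_{XX}-\tau_X^2-\sigma^2(\tau\tau_{ss}-\tau_s^2)
+\tau\tau_{ssss}-4\tau_s\tau_{sss}+3\tau_{ss}^2=0 .
\end{equation}
Suppose that $A_n=0$ for $n>L$. By Hirota's multisoliton formula \cite{H}, equation \eqref{bil} is solved by
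$$
\tau=\sum_{I\subset\{1,\dots,L\}}\ \prod_{n\in I}A_ne^{-\rho_nX}Z^n
\prod_{\substack{m,n\in I\\ m<n}}\left(-\frac{Q(m-n,\rho_m-\rho_n)}{Q(m+n,\rho_m+\rho_n)}\right).
$$
The formula is an algebraic identity on the curve $Q=0$, so it holds for complex parameters when the denominators are nonzero, as they are here. The series $\log\tau$ has the form \eqref{fser}. By uniqueness it equals $f$.

Thus $e^f=\sum_{d\le D}\tau_d(X)Z^d$ is a polynomial in $Z$, with $\tau_D\not\equiv0$. We have $D\ge1$, since $A_1\ne0$. The coefficient of $Z^{2D}$ in \eqref{bil} gives $\tau_D\tau_D''=(\tau_D')^2$. Hence $\tau_D=Ce^{-\rho X}$ with $C\ne0$. By Hirota's formula, $\rho=\sum_{n\in I}\rho_n$ for some nonempty set $I$.

The boundary condition \eqref{Bbc} reads
$$\tau\tau_X+\beta(\tau\tau_{ss}-\tau_s^2)=0\quad\text{at }X=0.$$
Its coefficient of $Z^{2D}$ gives $\rho=0$. This is impossible, since every $\rho_n$ lies in $(0,\infty)\cup-i(0,\infty)$.
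\end{proof}

\begin{remark}
Some restriction on $\sigma$ is needed in this proposition. For $\sigma=2$, the function $\tau=1+2e^{-\sqrt3X}Z+Z^2$ gives a solution of \eqref{Bq} and \eqref{Bbc}.
\end{remark}

\section{Proof of Theorem \ref{T2}}\label{sec:T2}
We now leave the long wave regime by analytic continuation. By \eqref{mono}, $\partial_h\alpha_m^2>0$. So the sets $\{\alpha_m=0\}$ are disjoint analytic curves in $P$, transversal to the lines of constant $k$. We call them \emph{cutoff curves}. Near a point of the $m$-th curve we use $(\alpha_m,k)$ as parameters; then $h$ is holomorphic in them. Elsewhere we use $(h,k)$.

\begin{lemma}\label{analytic}
Fix $n\ge2$ and a point of $P$. There are functions $d$ and $\Delta$, holomorphic in the local parameters, with the following property. A nearby point of $P$ is $n$-regular if and only if $d\ne0$. It is $n$-regular with $a_n^+\ne0$ if and only if $\Delta\ne0$.
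\end{lemma}
\begin{proof}
Keep the weights $\gamma_m$ of the given point fixed. The numbers $\alpha_m$ and $c_\bm$ and the operators $\cA_m$ are holomorphic in the local parameters. The kernel of $\cA_1$ has dimension one for all real $(h,k)$. By Lyapunov--Schmidt reduction, $(a_1^-,w_1)$ is holomorphic.

The same reduction gives holomorphic determinants $d_m$ such that $\cA_m$ is invertible exactly when $d_m\ne0$, and $d_m\cA_m^{-1}$ is holomorphic. The right-hand sides in the recursion stay in $H^\infty_{\gamma_m}$ for nearby complex parameters, because $\delta/j>\delta/m$ for $j<m$. Take $d=d_2\cdots d_n$ and $\Delta=d^La_n^+$ with $L$ large. If $d\equiv0$, take $\Delta=0$.
\end{proof}

Let $\mathcal P$ be either of the two properties in the lemma. On each component of the complement of the cutoff curves, $\mathcal P$ holds either nowhere or almost everywhere.

Near a cutoff curve, its two sides are given by $\alpha_m>0$ and $\alpha_m\in-i(0,\infty)$, with $k$ real. A holomorphic function of $(\alpha_m,k)$ which vanishes on one side vanishes identically. So the same alternative holds on both sides. The cutoff curves are locally finite and $P$ is connected. Therefore, if $\mathcal P$ holds at one point off these curves, it holds almost everywhere in $P$.

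Choose a height with $\sigma\notin\mathbb Z$, and let $N_0=\lfloor\sigma\rfloor+1$. By \eqref{rho} there is $k_*>0$ such that $\alpha_{N_0-1}^2>0>\alpha_{N_0}^2$ for $0<k<k_*$. On this interval (SA) holds and $N=N_0$. By Proposition \ref{limit}, the interval contains $n$-regular points for every $n$. By Proposition \ref{infinite}, it contains $n$-regular points with $a_n^+\ne0$ for infinitely many $n$.

Hence almost every point of $P$ satisfies (SA) and (SB), and has $a_n^+\ne0$ for all these $n$. This proves (A). For (B), apply Lemma \ref{analytic} in the single variable $k\in(0,k_*)$. Each of the countably many conditions fails only on a discrete set. \qed

\section{Proof of Theorem \ref{T3}}\label{sec:T3}
A standing mode produces a harmonic of frequency $2\omega$ which does not depend on $y$. This harmonic always propagates.

\subsection{The Fermi Golden Rule}
Let $\varrho>0$ and $\xi=\kappa(\varrho^2)$. If $\cA(0,\varrho^2)$ is invertible, there is a unique solution of $\cL(0,\varrho^2)Y_\varrho=0$ of the form
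\begin{equation}\label{Y}
Y_\varrho=\sum_\pm\chi_\pm\big(\tfrac12e^{\mp i\xi x}+q_\pm e^{\pm i\xi x}\big)\cosh\xi(z+1)+w,\qquad w\in H^\infty_1 .
\end{equation}
The quantities $q_\pm$ and $w$ are analytic in $\varrho$. With $F=\varphi(\cdot,0)$ and $Y=Y_{2\omega}(\cdot,0)$, define
$$
\Gamma(k)=\int_\R\big((3\lambda^2+k^2)F^2Y+F'^2Y-FF'Y'\big)dx .
$$

\begin{lemma}\label{Gamma}
For all $k$ outside a discrete set, $\cA(0,4\lambda)$ is invertible and $\Gamma(k)\ne0$.
\end{lemma}
\begin{proof}
By the analytic Fredholm theorem and the exponential decay of $F$, it suffices to prove this for small $k$. Then $\xi=2k+O(k^3)$.

Use Lemma \ref{match} with $p=0$ and $\ell=k$. For an element of the kernel it gives $c_+-c_-=O(Mk)$ and $\xi(c_++c_-)=O(Mk^3)$. So the kernel is trivial. For \eqref{Y} it gives $q_\pm=\frac12+O(k)$ and $w=O(k)$.

Together with \eqref{first}, this shows that $\nabla\varphi=O(k^2)$ and $\nabla Y_{2\omega}=O(k)$. In the integrals below, the ridge and the remainders therefore contribute $O(k^3)$. The other terms are exponentials, and $\int_0^\infty e^{-2\alpha_1x\pm i\xi x}dx=O(k^{-1})$. The only term which is not $O(k^3)$ is
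$$
2\int_0^\infty2\alpha_1\xi\,e^{-2\alpha_1x}\sin\xi x\,dx=4\alpha_1+O(k^4).
$$
Thus
$$
\int_\Omega\nabla(\varphi^2)\cdot\nabla Y_{2\omega}=4\alpha_1+O(k^3),\qquad
\int_\R(F^2)'Y'=4\alpha_1+O(k^3),
$$
and $\int F'^2Y=O(k^3)$. By Green's formula the first integral equals $4\lambda\int F^2Y$. Hence
$$\Gamma=\alpha_1-2\alpha_1+O(k^3)=-\tfrac12Sk^2+O(k^3).\qedhere$$
\end{proof}

\subsection{The test wave}
Fix $k$ as in Lemma \ref{Gamma}. Suppose that \eqref{close} holds on $[0,T]$, where $T=\vartheta^2\eps^{-2}$ and $\vartheta\in(0,1)$ will be chosen later. The constants $C$ below do not depend on $\vartheta$, $\delta$ or $\eps$.

Let $\Lambda=G_0^{1/2}$ and $v=\eta+i\Lambda\psi$. By \eqref{ZCS} and \eqref{DN},
\begin{equation}\label{veq}
v_t=-i\Lambda v+(Q_1+R_1)+i\Lambda(Q_2+R_2),\qquad\|R_1\|_2+\|R_2\|_2\le C\eps^3,
\end{equation}
where
$$
Q_1=-G_0(\eta G_0\psi)-\nabla\cdot(\eta\nabla\psi),\qquad
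Q_2=\tfrac12\big((G_0\psi)^2-|\nabla\psi|^2\big).
$$
Our inner product is linear in the first factor. Put $\zeta=\langle v,e\rangle$. Then
$$
|\zeta|=\eps(1+O(\delta)),\qquad\|(\eta,\psi)-W_\zeta\|\le C\delta\eps,\qquad
\dot\zeta=-i\omega\zeta+O(\eps^2).
$$
So $g=\eps^{-2}e^{2i\omega t}\zeta^2$ satisfies $|g|=1+O(\delta)$ and $|\dot g|\le C\eps$.

Let $j$ be a Schwartz function with integral one and Fourier support in $[-1,1]$. Let $a$ be the convolution of $g1_{[0,T]}$ with $L\eps\,j(L\eps t)$. Fix $L$ so large that $|a-g|\le1/4$ on $[\eps^{-1},T-\eps^{-1}]$. For small $\delta$, and $\eps$ small in terms of $\vartheta$,
\begin{equation}\label{corr}
|a|\le C,\qquad|\dot a|\le C\eps,\qquad\|a\|_2\le C\sqrt T,\qquad\Big|\int_0^Tg\bar a\,dt\Big|\ge T/2 .
\end{equation}
Write $a(t)=\int\hat a(r)e^{-irt}dr$, and define the $y$-independent function
$$
H(t,x)=\int\hat a(r)\,e^{-i(2\omega+r)t}\,\overline{Y_{2\omega+r}(x,0)}\,dr .
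$$

\begin{lemma}\label{test}
We have $H_t=-i\Lambda H$. For $0\le t\le T$, each of the functions $H$, $\Lambda H$, $\Lambda^2H$, $H_x$ is bounded by $C\sqrt T$ in $L^2$ and by $C$ in $L^\infty$.
\end{lemma}
\begin{proof}
By \eqref{Y} and Plancherel's theorem, the map $\hat a\mapsto H(0)$ is bounded in $L^2$ for $\hat a$ supported in a fixed small interval. It takes multiplication by $(2\omega+r)^2$ to $G_0$, and hence multiplication by $2\omega+r$ to $\Lambda$. This gives the equation and the $L^2$ bounds.

Each exponential in \eqref{Y} contributes a bounded multiple of $\int_0^Tg(t')I(t-t',x)dt'$, where
$$
I(t,x)=\int\hat j\Big(\frac r{L\eps}\Big)c(r)\,e^{\pm i\xi(r)x-irt}dr .
$$
Here $c$ is smooth, $\xi(r)=\kappa((2\omega+r)^2)$ and $\xi'(0)>0$. Let $C_0$ be large. If $|x|\ge C_0T$ and $|t|\le T$, one integration by parts gives $|I|\le C/T$.

If $|x|\le C_0T$, then $\eps^2|x|\le C_0$. Remove the affine part of $\xi(r)$ from the phase and rescale $r$ by $\eps$. The remaining amplitude is bounded in $C^2$, so $\|I(\cdot,x)\|_{L^1}\le C$. The term $w$ in \eqref{Y} is treated in the same way, without a phase.
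\end{proof}

\subsection{Completion of the proof}
By \eqref{veq} and Lemma \ref{test},
\begin{equation}\label{dual}
\langle v,H\rangle\Big|_0^T=\int_0^T\big(\langle Q_1+R_1,H\rangle+i\langle Q_2+R_2,\Lambda H\rangle\big)dt .
\end{equation}
Since $H$ is orthogonal to $e$, the left side is at most $C\delta\eps\sqrt T=C\delta\vartheta$ in modulus. The terms $R_1$, $R_2$ contribute at most $C\eps^3T^{3/2}=C\vartheta^3$.

In $Q_1$, move the outer operators onto $H$. The $L^\infty$ bounds of Lemma \ref{test} show that replacing $(\eta,\psi)$ by $W_\zeta$ in $Q_1$ and $Q_2$ costs at most $C\delta\eps^2T=C\delta\vartheta^2$.

The remaining integrand is a combination of $\zeta^2$, $|\zeta|^2$ and $\bar\zeta^2$, whose coefficients decay exponentially in $x$. A smooth multiplier in $r$ acts on $a$ as its value at $r=0$, up to a uniform error $O(\eps)$, because $\hat a$ is supported in $|r|\le L\eps$. So, with an error $O(\eps^3T)$, we may replace $H$ by $a(t)e^{-2i\omega t}\bar Y$ and $\Lambda$ by $2\omega$.

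The terms with $|\zeta|^2$ and $\bar\zeta^2$ now oscillate with frequencies $2\omega$ and $4\omega$. After an integration by parts in $t$ they contribute $O(\eps^2+\eps^3T)$. Up to a positive normalization constant, the coefficient of $\zeta^2\bar ae^{2i\omega t}=\eps^2g\bar a$ is
$$
\frac1{8i\omega}\int(FF'Y'-4\lambda^2F^2Y)\,dx
-\frac i{8\omega}\int(\lambda^2F^2-F'^2-k^2F^2)Y\,dx=\frac{i\Gamma}{8\omega}.
$$
Now \eqref{corr} and \eqref{dual} give, for some $c>0$,
$$
c|\Gamma|\vartheta^2\le C(\delta\vartheta+\vartheta^3+\eps).
$$
This is false if we choose first $\vartheta$, then $\delta$, and then $\eps_0$ small enough. Hence $T_0<T<\eps^{-2}$. \qed

\appendix
\section{Proof of Lemma \ref{apriori}}\label{app}
Put $\mu=m^2\omega'^2$ and $\mathcal F=\cL(mk,\mu)v$. By elliptic regularity, whose constants are polynomial in $m$, it is enough to bound
$$[v]=\|\langle x\rangle^r\nabla v\|_2+m\|\langle x\rangle^rv\|_2 .$$

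\emph{A flat bottom.} We remove the boundary data by subtracting their products with fixed functions of $z$ which vanish at $z=0$. Then we decompose $v$ into the lowest eigenfunction of $-\partial_z^2$ and its orthogonal complement.

On the complement $-\partial_z^2\ge\pi^2/4$. The energy estimate with the weight $(L^2+x^2)^{r/2}$, where $L$ is large, bounds this part with a constant polynomial in $m$.

The lowest component solves $-v_0''+\alpha^2v_0=f_0$, where $\alpha^2=m^2k^2-\kappa(\mu)^2$. For $\omega'$ near $\omega$ there are three cases.
\begin{enumerate}
\item[(1)] If $1\le m<N$, then $\alpha^2\ge c>0$ by (SA), and the Green function decays exponentially.
\item[(2)] If $m\ge N$, then $\alpha^2=-\xi^2<0$. Since $v_0$ decays, we integrate from $+\infty$ for $x>0$ and from $-\infty$ for $x<0$. The kernel $\xi^{-1}\sin\xi(x-x')$ is bounded by $|x-x'|$. So $\|\langle x\rangle^rv_0\|_{H^1}\le C\|\langle x\rangle^{r+3}f_0\|_2$, uniformly in $\xi$.
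\item[(3)] If $m=0$, one such integration bounds $v_0'$.
\end{enumerate}

\emph{The ridge.} Let $\chi$ be a smooth function which vanishes near the ridge and satisfies $\chi_z=0$ at $z=-1$. Choose it equal to $1$ outside a compact set $\mathcal K$ which does not meet $z=0$. Apply the flat estimate to $\chi v$, extended by zero. We obtain
\begin{equation}\label{loc}
[v]\le C(1+m)^{r'}\big(|\mathcal F|_{r'}+\|v\|_{H^1(\mathcal K\cap\Omega)}\big).
\end{equation}
For $m=0$ we first subtract from $v$ its mean over $\mathcal K\cap\Omega$.

Near $\mathcal K$ the equation is $(-\Delta+m^2k^2)v=f$, with a Neumann condition on the bottom. Repeated use of the local energy estimate gives, for every $q$ and all $m\ge1$,
$$
\|v\|_{H^1(\mathcal K\cap\Omega)}\le C_q\big(m^{-q}\|v\|_2+|\mathcal F|_{r'}\big).
$$
For large $m$ the first term is absorbed in \eqref{loc}.

Finitely many $m$ remain. Suppose that the estimate fails for one of them. Then there is a sequence with $[v]=1$, $|\mathcal F|_{r'}\to0$ and $\omega'\to\omega$. By local regularity a subsequence converges in $H^1(\mathcal K\cap\Omega)$, and by \eqref{loc} the limit is not zero. The limit solves $\cL(mk,m^2\lambda)v=0$ and has $[v]\le1$.

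For $m\ge2$ this contradicts (SB). For $m=1$ the limit is a multiple of $\varphi$, which the orthogonality condition excludes. For $m=0$ it is a constant, which the normalization excludes. \qed

\begin{thebibliography}{KMV}
\bibitem[BC]{BC} D. Bambusi, S. Cuccagna, On dispersion of small energy solutions to the nonlinear Klein Gordon equation with a potential, Amer. J. Math. 133 (2011).
\bibitem[BJ]{BJ} A.-S. Bonnet-Ben Dhia, P. Joly, Mathematical analysis of guided water waves, SIAM J. Appl. Math. 53 (1993).
\bibitem[Co]{Co} A. Constantin, Edge waves along a sloping beach, J. Phys. A 34 (2001).
\bibitem[GS]{GS} Z. Gang, I. M. Sigal, Relaxation of solitons in nonlinear Schr\"odinger equations with potential, Adv. Math. 216 (2007).
\bibitem[Ga]{Ga} R. M. Garipov, Unsteady waves above an underwater ridge, Dokl. Akad. Nauk SSSR 161 (1965).
\bibitem[GB]{GB} R. T. Guza, A. J. Bowen, Finite amplitude edge waves, J. Marine Res. 34 (1976).
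\bibitem[H]{H} R. Hirota, Exact $N$-soliton solutions of the wave equation of long waves in shallow-water and in nonlinear lattices, J. Math. Phys. 14 (1973).
\bibitem[IP]{IP} G. Iooss, P. I. Plotnikov, Small divisor problem in the theory of three-dimensional water gravity waves, Mem. Amer. Math. Soc. 200 (2009).
\bibitem[IPT]{IPT} G. Iooss, P. I. Plotnikov, J. F. Toland, Standing waves on an infinitely deep perfect fluid under gravity, Arch. Ration. Mech. Anal. 177 (2005).
\bibitem[J]{J} D. S. Jones, The eigenvalues of $\nabla^2u+\lambda u=0$ when the boundary conditions are given on semi-infinite domains, Proc. Cambridge Philos. Soc. 49 (1953).
\bibitem[KMV]{KMV} N. Kuznetsov, V. Maz'ya, B. Vainberg, Linear Water Waves: A Mathematical Approach, Cambridge University Press, 2002.
\bibitem[L]{L} D. Lannes, The Water Waves Problem, American Mathematical Society, 2013.
\bibitem[MW]{MW} A. A. Minzoni, G. B. Whitham, On the excitation of edge waves on beaches, J. Fluid Mech. 79 (1977).
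\bibitem[NP]{NP} S. A. Nazarov, B. A. Plamenevsky, Elliptic Problems in Domains with Piecewise Smooth Boundaries, de Gruyter, 1994.
\bibitem[S]{S} I. M. Sigal, Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, Comm. Math. Phys. 153 (1993).
\bibitem[SW]{SW} A. Soffer, M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999).
\bibitem[U]{U} F. Ursell, Trapping modes in the theory of surface waves, Proc. Cambridge Philos. Soc. 47 (1951).
\bibitem[W]{W} G. B. Whitham, Nonlinear effects in edge waves, J. Fluid Mech. 74 (1976).
\end{thebibliography}
\end{document}
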